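\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Hardy's uncertainty principle for singular potentials]
{From Strichartz estimates to the sharp Hardy uncertainty principle
for singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Escauriaza, Kenig, Ponce and Vega extended Hardy's uncertainty principle, with its
sharp constant, to the equation $(i\partial_t+\Delta)u=Vu$ with bounded potentials.
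We prove it, with the same constant, for singular potentials up to the
scaling-critical exponents. These include complex potentials in $L_t^rL_x^s$ with
$2/r+n/s=2$, real potentials in $L^{n/2}+L^\infty$, periodic potentials locally in
$L^{n/2}$, and many-body Coulomb potentials. The exponent $n/2$ cannot be lowered.
The main tool is a Carleman estimate with Gaussian weights in Strichartz spaces,
which we derive from estimates for the free equation. As an application, the
principle holds for $L^2$ solutions of the mass-critical and $H^1$ solutions of the
energy-critical nonlinear Schr\"odinger equation.
\end{abstract}

\maketitle

\section{Introduction and main results}

A nonzero function and its Fourier transform cannot both be too small at infinity,
and Hardy \cite{Ha} located the borderline at a matching pair of Gaussians. Up to a
dilation and unimodular factors, $e^{iT\Delta}$ is the Fourier transform. Hardy's
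theorem therefore implies that a solution of the free Schr\"odinger equation is zero if
\begin{equation}\label{hardy}
\big\|e^{|x|^2/\beta^2}u(0)\big\|_{2}+\big\|e^{|x|^2/\alpha^2}u(T)\big\|_{2}<\infty,
\qquad \alpha,\beta>0,\quad\alpha\beta<4T.
\end{equation}
The problem studied here is to decide how singular a potential may be in
\begin{equation}\label{sch}
(i\partial_t+\Delta)u=V(x,t)u,\qquad (x,t)\in\R^n\times[0,T],
\end{equation}
without destroying this property.

Bounded potentials were treated by Escauriaza, Kenig, Ponce and Vega, first for
$\alpha\beta<2T$ in \cite{EKPV1} and then in the full range in \cite{EKPV2}. They
assume either that $\|V\|_{L^1_tL^\infty(|x|>L)}\to0$ as $L\to\infty$, or that $V$ is
real and independent of time up to a term with Gaussian decay. Later work deals
with magnetic fields \cite{CF}, variable metrics \cite{FSW} and negatively curved
manifolds \cite{MSZ}. The method is an $L^2$ commutator argument in which $V$ enters
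through its supremum. For this reason the nonlinear version in \cite{EKPV1} concerns
solutions in $H^k$ with $k>n/2$. Scaling-critical potentials are allowed in the
two-time uniqueness theorem of Ionescu and Kenig \cite{IK}, but there the solution
must vanish on a half-space at both times. To our knowledge, Hardy's principle has
remained open for such potentials, and also for atomic Hamiltonians.

We settle this question using an idea of Seo \cite{Se}, who studied continuation
from half-spaces. He showed that a Carleman estimate with linear weights follows
abstractly from space-time estimates for the free equation, in his case those given
by a uniform resolvent bound. One decomposes the frequencies dyadically in the
direction of the weight, and each piece is controlled by the free estimate. The
potential then enters through a single quantity $[V]$. We carry this scheme over to
Gaussian weights.

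We first describe the spaces. For a subspace $\Pi\subset\R^n$ of dimension $d\ge1$,
write $x=(y,z)\in\Pi\times\Pi^\perp$. Call $(\Pi,q,p)$ admissible if
\[
2\le q\le\infty,\qquad 2\le p<\infty,\qquad 2/q+d/p=d/2.
\]
Fix finitely many admissible triples, including $(\R^n,\infty,2)$, at most one of
which has $q=2$. On $\R^n\times[0,T]$ put
\[
X=\bigcap L^q_tL^p_yL^2_z,\qquad X'=\sum L^{q'}_tL^{p'}_yL^2_z,\qquad
[V]=\sup_{\|u\|_X\le1}\|Vu\|_{X'},
\]
where $X$ carries the maximum of the norms. Subspaces $\Pi\ne\R^n$ are needed only
for many-body potentials. The letter $Q$ denotes a cube of the standard unit grid in
$\R^n$, and $x_Q$ is its center.

\begin{defn}
A potential $V$ is \emph{of Strichartz type} if for every $\eps>0$ it can be written
as $V_1+V_2$ with $V_2$ bounded and $\sup_Q[\chi_QV_1]<\eps$.
\end{defn}

\begin{rem}
For each of the chosen triples, H\"older's inequality gives
\begin{equation}\label{holder}
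[V]\le\|V\|_{L^r_tL^s_yL^\infty_z},\qquad 1/r=1-2/q,\quad 1/s=1-2/p.
\end{equation}
All scaling-critical pairs, $2/r+d/s=2$ with $r\ge1$ and $s>1$, arise in this way.
\end{rem}

Our first theorem concerns complex, time-dependent potentials which are small at
infinity.

\begin{thm}\label{thmA}
Let $V$ be of Strichartz type with $[\chi_{\{|x|>L\}}V]\to0$ as $L\to\infty$. If
$u\in C([0,T];L^2)\cap X$ solves \eqref{sch} and satisfies \eqref{hardy}, then
$u\equiv0$.
\end{thm}

Such a $V$ is a bounded function plus one with small $[\,\cdot\,]$, so the usual
contraction argument gives a unique solution in this class for every $L^2$ datum.
The choice $X=L^\infty_tL^2_x$ recovers the first case of \cite{EKPV2}. By
\eqref{holder} and truncation, the theorem applies to every
\[
V\in L^r_tL^s_x,\qquad 2/r+n/s=2,\quad 1\le r<\infty,\quad 1<s<\infty,
\]
and to every $V\in C([0,T];L^{n/2})$ when $n\ge3$. No smallness is required.

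The second theorem needs no decay. We will see that a real time-independent $V$ of
Strichartz type has form bound zero relative to $-\Delta$, so that $H=-\Delta+V$ is
defined as a form sum.

\begin{thm}\label{thmB}
Let $V=V(x)$ be real and of Strichartz type, and let $u_0\in L^2$. If
$u(t)=e^{-itH}u_0$ satisfies \eqref{hardy}, then $u_0=0$.
\end{thm}

\begin{cor}\label{cor}
Theorem \ref{thmB} applies to the following real potentials:
\begin{itemize}
\item[(i)] $V\in L^{n/2}+L^\infty$, or $V$ periodic and locally in $L^{n/2}$, if $n\ge3$;
\item[(ii)] $V$ with $\sup_Q\|V\|_{L^s(Q)}<\infty$ for some $s>\max(1,n/2)$;
\item[(iii)] $\sum_iv_i(x_i)+\sum_{i<j}v_{ij}(x_i-x_j)$ on $\R^{3N}$, with
$v_i,v_{ij}\in L^s(\R^3)+L^\infty(\R^3)$ and $s>3/2$. This includes all atomic and
molecular Coulomb Hamiltonians with fixed nuclei.
\end{itemize}
\end{cor}

\begin{proof}
In (i) and (ii) take $V_1=V\chi_{\{|V|>M\}}$ with $M$ large. It is uniformly small in
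$L^{n/2}(Q)$, respectively in $L^{s_1}(Q)$ for $\max(1,n/2)<s_1<s$, and
\eqref{holder} applies. In (iii) truncate each term in the same way. Each term
depends only on the projection of $x$ to a three-dimensional subspace $\Pi$, and the
corresponding triple has $q>2$.
\end{proof}

Section \ref{sec2} collects the estimates we need in $X$. Section \ref{sec3} derives
the Carleman estimate for linear weights, and Section \ref{sec4} passes to Gaussian
weights, which is the main new step. In Section \ref{sec5} we prove uniqueness for
solutions having some Gaussian decay at all times. Sections \ref{sec6} and
\ref{sec7} establish this decay in the settings of the two theorems. Nonlinear
equations are treated in Section \ref{sec8}, and optimality in Section \ref{sec9}.

By scaling we take $T=1$. We write $D=-i\nabla$ and $\langle f,g\rangle=\int f\bar g\,dx$.
Equations are understood in distributions, and $C$ may change from line to line.

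\section{Strichartz estimates}\label{sec2}

The only dispersive input is the free estimate
\begin{equation}\label{free}
\|e^{it\Delta}h\|_X+\bigg\|\int_0^te^{i(t-s)\Delta}G(s)\,ds\bigg\|_X
\le C\big(\|h\|_2+\|G\|_{X'}\big),
\end{equation}
together with its time reversal. For one triple with $\Pi=\R^n$ this is the
Strichartz estimate, including the endpoint \cite{KT}. For a general $\Pi$, factor
off the isometry $e^{it\Delta_z}$, expand in an orthonormal basis of $L^2_z$ and use
Minkowski's inequality. For two different triples, the integral over all $s$ is
bounded by the homogeneous estimate and its dual. Since $q_1'<q_2$, the
Christ--Kiselev lemma \cite{CK} allows us to restrict it to $s<t$.

Translations in $x$ and unimodular multipliers are isometries of $X$ and $X'$. If
sets $E_j$ cover $\R^n\times[0,1]$ with overlap at most $N$, then Minkowski's
inequality gives
\begin{equation}\label{mink}
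\|f\|_X^2\le\sum_j\|\chi_{E_j}f\|_X^2,\qquad
\sum_j\|\chi_{E_j}F\|_{X'}^2\le N\|F\|_{X'}^2 .
\end{equation}
Sobolev's inequality for $y\mapsto\|f(y,\cdot)\|_{L^2_z}$ gives
\begin{equation}\label{sob}
\|f\|_X\le C\|f\|_{L^\infty_tH^1_x},
\end{equation}
and dually $X'\subset L^1_tH^{-1}_x$. We also use the localized norms
\[
\|f\|_Y^2=\sum_Q\|\chi_Qf\|_X^2,\qquad \|F\|_{Y'}^2=\sum_Q\|\chi_QF\|_{X'}^2 .
\]
Translations are uniformly bounded in these norms. Moreover $\|f\|_X\le\|f\|_Y$,
$\iint|Ff|\le\|F\|_{Y'}\|f\|_Y$, and
\begin{equation}\label{VY}
\|(V_1+V_2)f\|_{Y'}\le\sup_Q[\chi_QV_1]\,\|f\|_Y+\|V_2\|_\infty\|f\|_{L^2_{t,x}}.
\end{equation}

Fix $\psi\in C_0^\infty((1/2,2))$ with $\psi\ge0$ and
$\sum_{j\in\mathbb Z}\psi(2^{-j}r)=1$ for $r>0$.

\begin{lem}\label{LP}
Let $S=\gamma+2k\cdot D$ with $(k,\gamma)\in\R^{n+1}\setminus\{0\}$, and let
$P_\mu=\psi(S/\mu)$ for $\mu=\pm2^j$. Then, for $v\in L^\infty_tL^2_x$, $G\in X'$ and
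uniformly in $k,\gamma$,
\[
\|v\|_X^2\le C\sum_\mu\|P_\mu v\|_X^2,\qquad
\sum_\mu\|P_\mu G\|_{X'}^2\le C\|G\|_{X'}^2 .
\]
\end{lem}

\begin{proof}
By Minkowski's inequality it suffices to know that $h$ and
$(\sum|P_\mu h|^2)^{1/2}$ have comparable norms in $L^p_yL^2_z$ for $1<p<\infty$.
Take the Fourier transform in $z$, with dual variable $\zeta$, and write
$k=(k_y,k_z)$. If $k_y=0$, the $P_\mu$ become multiplications and the claim is
clear. Otherwise a unimodular factor $e^{iy\cdot c(\zeta)}$ conjugates $S$ to
$2k_y\cdot D_y$. The claim is then the Hilbert-valued Littlewood--Paley theorem on
the lines parallel to $k_y$.
\end{proof}

Let $A=-i(x\cdot\nabla+n/2)$, so that $e^{isA}g(x)=e^{ns/2}g(e^sx)$. The positivity
in the next lemma is known from Soffer's work on monotonic propagation
estimates \cite{So}.

\begin{lem}\label{tanh}
Let $\nu(t)$ be real and continuous, and let $M=\tanh((A+\nu(t))/R)$ with
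$R\ge R_0(n)$. If $g$ is continuous in $t$ with values in the Schwartz class, then
$\Re\langle Mg,i\Delta g\rangle\ge0$ for each $t$, and
\begin{equation}\label{MY}
\|Mg\|_Y\le C\big(\|g\|_Y+\|e^{|x|}\chi_{\{|x|>R+1\}}g\|_X\big)
\end{equation}
with $C$ independent of $R$ and $\nu$.
\end{lem}

\begin{proof}
We use the formula
\begin{equation}\label{kernel}
\tanh\frac\zeta R=\frac R{2i}\,\mathrm{p.v.}\!\int_\R
\frac{e^{is\zeta}}{\sinh(\pi Rs/2)}\,ds,\qquad|\Im\zeta|<\frac{\pi R}2 .
\end{equation}
Since $\partial_je^{isA}=e^{is(A-i)}\partial_j$, it gives
$\partial_jMg=\tanh((A+\nu-i)/R)\partial_jg$. Hence
\[
\Re\langle Mg,i\Delta g\rangle
=-\sum_j\Im\big\langle\tanh((A+\nu-i)/R)\partial_jg,\partial_jg\big\rangle\ge0,
\]
because $\Im\tanh\zeta\le0$ when $-\pi/2<\Im\zeta\le0$.

Write $M=M_0+M_1$ according to $|s|<1/R$ and $|s|>1/R$ in \eqref{kernel}. The norm
of $e^{isA}$ on $Y$ is at most $Ce^{C|s|}$, so $M_1$ is uniformly bounded on $Y$ for
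large $R$.

On $E=L^p_yL^2_z$, for fixed $t$, the operators $U_s=e^{-\kappa s}e^{is(A+\nu)}$ with
$\kappa=d(1/2-1/p)$ form a group of isometries. We have
\[
M_0=\mathrm{p.v.}\!\int_{|s|<1/R}\Big(\frac1{i\pi s}+O(R)\Big)U_s\,ds .
\]
The transference principle \cite{CW} states that, for $K\in L^1(\R)$, the norm of
$\int K(s)U_s\,ds$ on $E$ is at most that of convolution with $K$ on $L^p(\R;E)$.
Truncated Hilbert transforms are uniformly bounded on the latter space, by Fubini's
theorem and the Hilbert-valued theorem of M.~Riesz. Thus $M_0$ is uniformly bounded
on $X$.

Finally, $M_0(\chi_Qg)$ is supported within distance $C(1+|x_Q|/R)$ of $x_Q$. The
cubes with $|x_Q|\le2R$ therefore contribute at most $C\|g\|_Y$ to $\|M_0g\|_Y$. The
others contribute at most $C\sum|x_Q|^{n/2}\|\chi_Qg\|_X$, which is bounded by the
last term of \eqref{MY}.
\end{proof}

\section{Carleman estimates with linear weights}\label{sec3}

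For non-endpoint Lebesgue spaces, estimates of the following kind are due to Kenig
and Sogge \cite{KS} and Ionescu and Kenig \cite{IK}. We obtain the version we need
from \eqref{free} by the decomposition of \cite{Se}.

\begin{prop}\label{linear}
Let $\ell$ be a real affine function of $(x,t)$. Suppose that $u\in C([0,1];L^2)$,
$(i\partial_t+\Delta)u=F$, $e^\ell u\in L^\infty_tL^2_x$ and $e^\ell F\in X'$. Then
\[
\|e^\ell u\|_X\le C\big(\|e^\ell F\|_{X'}+\|e^\ell u(0)\|_2+\|e^\ell u(1)\|_2\big)
\]
with $C$ independent of $\ell$.
\end{prop}

\begin{proof}
Let $\ell=k\cdot x+\gamma t+\ell_0$. Put $v=e^{\ell-i|k|^2t}u$ and
$G=-ie^{\ell-i|k|^2t}F$. Then
\[
\partial_tv=i\Delta v+Sv+G,\qquad S=\gamma+2k\cdot D .
\]
If $S=0$ we use \eqref{free}. Otherwise let $v_\mu=P_\mu v$ and $G_\mu=P_\mu G$. For
$\mu<0$ we solve forward in time:
\[
v_\mu(t)=e^{t(i\Delta+S)}v_\mu(0)+\int_0^te^{(t-s)(i\Delta+S)}G_\mu(s)\,ds .
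\]
Choose a Schwartz function on $\R^2$ which equals $e^{-ar}$ for $a\ge0$ and
$1/2\le r\le2$, and write it as $\iint h(\tau,\eta)e^{i(\tau a+\eta r)}d\tau d\eta$
with $h\in L^1$. Taking $a=|\mu|(t-s)$ and $r=S/\mu$, we find that $v_\mu(t)$ equals
\[
\iint h(\tau,\eta)\,e^{i\tau|\mu|t}e^{i\eta S/\mu}
\bigg(e^{it\Delta}v_\mu(0)+\int_0^te^{i(t-s)\Delta}e^{-i\tau|\mu|s}G_\mu(s)\,ds\bigg)
d\tau d\eta .
\]
The operator $e^{i\eta S/\mu}$ is a translation times a unimodular constant. So
\eqref{free} gives $\|v_\mu\|_X\le C(\|v_\mu(0)\|_2+\|G_\mu\|_{X'})$. For $\mu>0$ we
solve backward from $t=1$ and get the same bound with $v_\mu(1)$. Lemma \ref{LP}
sums these estimates.
\end{proof}

\section{Carleman estimates with Gaussian weights}\label{sec4}

The modulus of a free Gaussian solution is a multiple of $e^{-|x|^2/w(t)}$, where $w$
is a positive quadratic polynomial with
\begin{equation}\label{disc}
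2ww''-(w')^2=64 .
\end{equation}
Our weights are small perturbations of the reciprocals of these Gaussians.

\begin{prop}\label{gauss}
Let $w$ be a positive quadratic polynomial satisfying \eqref{disc}, and let
$0<\eps\le1$. For $b\in\R^n$ and $R\ge R_0(n)$ put
\[
\phi(x,t)=\frac{|x-b|^2}{w(t)}+4\eps R^2\int_0^t\frac{s\,ds}{w(s)} .
\]
Suppose that $u\in C([0,1];L^2)$ and $(i\partial_t+\Delta)u=F$, and that for some
$\eta>0$
\begin{equation}\label{margin}
e^{(1/w+\eta)|x|^2}u\in X,\qquad e^{(1/w+\eta)|x|^2}F\in X' .
\end{equation}
Then
\begin{equation}\label{carl}
\|e^\phi u\|_Y+R^{1/2}\|e^\phi u\|_{L^2_{t,x}}\le C\big(\|e^\phi F\|_{Y'}+\mathcal E\big),
\end{equation}
where $C$ depends only on $X$, $w$ and $\eps$, and
\[
\mathcal E=\|e^\phi u(0)\|_2+\|e^\phi u(1)\|_2
+\big\|e^{|x-b|}\chi_{\{|x-b|>R\}}e^\phi u\big\|_X .
\]
\end{prop}

\begin{proof}
After a translation we may take $b=0$. Put $f=e^\phi u$ and $G=e^\phi F$. All the
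norms below are finite by \eqref{margin}. We will prove
\begin{align}
\|f\|_Y&\le C\big(\|G\|_{Y'}+R^{1/2}\|f\|_{L^2_{t,x}}+\mathcal E\big),\label{step1}\\
R\|f\|_{L^2_{t,x}}^2&\le C\mathcal E^2+C\|G\|_{Y'}\big(\|f\|_Y+\mathcal E\big).\label{step2}
\end{align}
Inserting \eqref{step2} into the square of \eqref{step1} and absorbing $\|f\|_Y$
gives \eqref{carl}.

\smallskip
\emph{Proof of \eqref{step1}.} We compare $\phi$ with its tangent planes, in the
spirit of Wolff \cite{W}. The cubes with $|x_Q|>2R$ contribute at most $C\mathcal E$
to $\|f\|_Y$, so let $|x_Q|\le2R$. Put $N=\lceil R\rceil$ and, for $0\le j\le N$,
\[
t_j=j/N,\qquad J_j=\{|t-t_j|<1/N\},\qquad J_j'=\{|t-t_j|\le1/(2N)\}.
\]
Let $\ell$ be the first-order Taylor polynomial of $\phi$ at $(x_Q,t_j)$. At $x=x_Q$
we have $|\partial_t\nabla\phi|\le CR$ and $|\partial_t^2\phi|\le CR^2$. Hence
\[
\phi(x,t)-\ell(x,t)=\frac{|x-x_Q|^2}{w(t)}+O(1+|x-x_Q|),\qquad x\in\R^n,\ t\in J_j .
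\]
So for $t\in J_j$ we have $e^\phi\le Ce^\ell$ on $Q$, and
$e^\ell\le C\theta_Qe^\phi$ everywhere, where $\theta_Q=e^{-|x-x_Q|}$. In particular
no cutoff in $x$ is needed.

Take $\zeta_j(t)$ supported in $J_j$, equal to $1$ on $J_j'$, with $0\le\zeta_j\le1$
and $|\zeta_j'|\le CN$. Apply Proposition \ref{linear} to $\zeta_ju$, and estimate the
term $\zeta_j'u$ in $L^1_tL^2_x\subset X'$ by the Cauchy--Schwarz inequality in $t$.
We get
\[
\|\chi_{Q\times J_j'}f\|_X\le C\Big(\|\chi_{J_j}\theta_QG\|_{X'}
+N^{1/2}\|\chi_{J_j}\theta_Qf\|_{L^2_{t,x}}
+\sum_{t=0,1}\chi_{J_j}(t)\|\theta_Qf(t)\|_2\Big).
\]
Square this and sum over $j$ using \eqref{mink}, and then sum over $Q$. We have
$\sum_Q\theta_Q^2\le C$. Also
$\|\theta_QG\|_{X'}\le C\sum_{Q'}e^{-|x_Q-x_{Q'}|}\|\chi_{Q'}G\|_{X'}$, so that
$\sum_Q\|\theta_QG\|_{X'}^2\le C\|G\|_{Y'}^2$. This proves \eqref{step1}.

\smallskip
\emph{Proof of \eqref{step2}.} Assume first that $f$ is absolutely continuous in $t$
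with values in the Schwartz class. Put $\omega=w'/(8w)$ and $g=e^{-i\omega|x|^2}f$.
A direct computation gives
\begin{align*}
\partial_tg={}&i\Delta g-4i\omega Ag
+i\Big(\frac4{w^2}-4\omega^2-\omega'\Big)|x|^2g\\
&+\frac4w(A+\eps R^2t)g-ie^{-i\omega|x|^2}G .
\end{align*}
The coefficient of $i|x|^2g$ is $(64+(w')^2-2ww'')/(16w^2)$, which vanishes by
\eqref{disc}. Let $Z=(A+\eps R^2t)/R$ and $M=\tanh Z$. In
\[
\frac d{dt}\langle Mg,g\rangle
=\eps R\langle\operatorname{sech}^2Z\,g,g\rangle+2\Re\langle Mg,\partial_tg\rangle,
\]
the term $-4i\omega Ag$ contributes nothing, because $M$ commutes with $A$. The term
$i\Delta g$ contributes a nonnegative amount by Lemma \ref{tanh}. Therefore
\[
\frac d{dt}\langle Mg,g\rangle\ge
R\Big\langle\Big(\eps\operatorname{sech}^2Z+\frac8wZ\tanh Z\Big)g,g\Big\rangle
-2\int|Mg||G|\,dx .
\]
The function $\eps\operatorname{sech}^2r+8w^{-1}r\tanh r$ has a positive lower bound
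for $r\in\R$ and $t\in[0,1]$. Integrating in $t$, and using $\|M\|_{L^2\to L^2}\le1$
and \eqref{MY}, we obtain \eqref{step2}, even with $\{|x|>R+1\}$ in place of
$\{|x|>R\}$ in $\mathcal E$.

In general, let $u_\delta$ and $F_\delta$ be mollifications in $x$ with a nonnegative
kernel supported in $\{|x|\le\delta\}$. By \eqref{margin}, $e^\phi u_\delta$ has the
regularity assumed above for small $\delta$. The function $|e^\phi u_\delta|$ is at
most the mollification of $e^{C\delta(1+|x|)}|f|$, and similarly for $F_\delta$. By
\eqref{margin} again, the factor $e^{C\delta(1+|x|)}$ changes each norm in question by
$o(1)$ as $\delta\to0$. Fatou's lemma now gives \eqref{step2}.
\end{proof}

\section{Uniqueness for solutions with Gaussian decay}\label{sec5}

\begin{prop}\label{core}
Let $V$ be of Strichartz type, and let $u\in C([0,1];L^2)$ solve \eqref{sch} and
satisfy \eqref{hardy} with $T=1$. If
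\begin{equation}\label{apriori}
\|e^{k\cdot x}u\|_X\le Ce^{C|k|^2}\qquad\text{for all }k\in\R^n,
\end{equation}
then $u\equiv0$.
\end{prop}

As in \cite{EKPV2}, we improve the rate of decay step by step, by moving the center
of the weight. For a continuous real function $\rho$ on $[0,1]$, let
$\mathcal P(\rho)$ be the statement
\[
\sup_{k\in\R^n}\big\|e^{k\cdot x-\rho(t)|k|^2/4}u\big\|_X<\infty .
\]
It is related to Gaussian decay by the identity
\begin{equation}\label{gint}
e^{|x|^2/\rho}=\Big(\frac\rho{4\pi}\Big)^{n/2}\int_{\R^n}e^{k\cdot x-\rho|k|^2/4}\,dk,
\qquad\rho>0 .
\end{equation}
For $c>0$ define
\[
\rho_c(t)=(1-t)\beta^2+t\alpha^2-ct(1-t),\qquad
m_c=\frac{(c-\alpha^2-\beta^2)^2+4(16-\alpha^2\beta^2)}{4c},
\]
and $w_c=\rho_c+m_c$. The constant $m_c$ is chosen so that $w_c$ satisfies
\eqref{disc}. Thus $w_c$ has discriminant $-64$ and is positive. The hypothesis
$\alpha\beta<4$ is used only through
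\begin{equation}\label{mstar}
m_*:=\inf_{c>0}m_c>0 .
\end{equation}

\begin{lem}\label{step}
Under the hypotheses of Proposition \ref{core}, if $\mathcal P(\rho)$ holds for some
$\rho<w_c$, then $\mathcal P(\rho_c+\delta)$ holds for every $\delta>0$.
\end{lem}

\begin{proof}
Write $w=w_c$ and $m=m_c$. By \eqref{gint}, $e^{(1/w+2\eta)|x|^2}u\in X$ for some
$\eta>0$. Since $\sup_Q[\chi_QV]<\infty$, summation over the cubes shows that
\eqref{margin} holds with $F=Vu$. Choose $K$ so large that
\[
\frac{|x-b|^2}w+|x-b|\le\Big(\frac1w+\eta\Big)|x|^2+C
\qquad\text{whenever }|x-b|>K|b|,
\]
with $C$ independent of $b$. Fix $0<\eps\le1$ and apply Proposition \ref{gauss} with
$R=K|b|$.

The second term of $\phi$ lies between $0$ and $C_1\eps K^2|b|^2$, where
$C_1=4/\min w$. At the endpoints we have $w(0)=\beta^2+m$, $w(1)=\alpha^2+m$, and
\[
\frac{|x-b|^2}{\beta^2+m}\le\frac{|x|^2}{\beta^2}+\frac{|b|^2}m,\qquad
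\frac{|x-b|^2}{\alpha^2+m}\le\frac{|x|^2}{\alpha^2}+\frac{|b|^2}m .
\]
So \eqref{hardy} and the choice of $K$ give
$\mathcal E\le C\exp(|b|^2/m+C_1\eps K^2|b|^2)$.

The constant in \eqref{carl} is now fixed. Split $V=V_1+V_2$ with
$\sup_Q[\chi_QV_1]$ small compared with its reciprocal. By \eqref{VY}, the term
$\|e^\phi Vu\|_{Y'}$ is absorbed in the left side of \eqref{carl} as soon as $|b|$ is
large. For such $b$,
\[
\big\|e^{|x-b|^2/w}u\big\|_X\le C\exp\big(|b|^2/m+C_1\eps K^2|b|^2\big).
\]
Given $k$, take $b=-mk/2$. Then
\[
k\cdot x\le\frac{|x-b|^2}w+k\cdot b+\frac{w|k|^2}4
=\frac{|x-b|^2}w-\frac{|b|^2}m+\frac{\rho_c|k|^2}4 .
\]
This proves the bound in $\mathcal P(\rho_c+C_1\eps K^2m^2)$ for large $|k|$, and
\eqref{apriori} covers the remaining $k$. Since $\eps$ is arbitrary, the lemma
follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
By \eqref{apriori}, $\mathcal P(\rho)$ holds for some constant $\rho$. As $c\to0$,
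$w_c\to\infty$ uniformly on $[0,1]$. So Lemma \ref{step} gives
$\mathcal P(\rho_c+m_*/4)$ for some $c>0$. Moreover
\[
w_{c+m_*}\ge\rho_c-m_*/4+m_*>\rho_c+m_*/4 .
\]
The lemma therefore allows us to increase $c$ by $m_*$ any number of times. For
$0<t<1$ we have $\rho_c(t)\to-\infty$ as $c\to\infty$, and hence
$\|e^{k\cdot x}u(t)\|_2\to0$ as $|k|\to\infty$. Since
$1\le e^{k\cdot x}+e^{-k\cdot x}$, we conclude that $u(t)=0$.
\end{proof}

\section{Potentials small at infinity}\label{sec6}

It remains to verify \eqref{apriori}. For potentials with small $L^1_tL^\infty_x$
norm, the persistence of exponential decay between two times is due to Kenig, Ponce
and Vega \cite{KPV}; see also \cite{IK}. We give an argument which needs only
Proposition \ref{linear}.

\begin{proof}[Proof of Theorem \ref{thmA}]
We first show that $e^{k\cdot x}u\in X$ for each fixed $k\neq0$. Let
\[
a_\pm(\xi)=\pi^{-1/2}\int_{-\infty}^{\pm k\cdot\xi/|k|}e^{-r^2}dr,\qquad
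U_\pm(t)=e^{it\Delta}a_\pm(D).
\]
The symbols $a_\pm$ are entire and $a_++a_-=1$. For $\kappa$ on the segment from $0$
to $k$, the function $a_-(\xi+i\kappa)$ is bounded and has Gaussian decay as
$k\cdot\xi\to+\infty$. Hence
\[
\big|e^{-it(\xi+i\kappa)^2}a_-(\xi+i\kappa)\big|
=e^{2t\kappa\cdot\xi}|a_-(\xi+i\kappa)|\le C_k,\qquad0\le t\le1 .
\]
By a shift of contour and Plancherel's theorem, $U_-(t)$ is bounded on
$L^2(e^{2\kappa\cdot x}dx)$ uniformly for $0\le t\le1$. The same holds for $U_+(t)$
with $-1\le t\le0$. The adjoints are bounded on $L^2(e^{-2\kappa\cdot x}dx)$. Define
\[
\mathcal GF(t)=-i\int_0^tU_-(t-s)F(s)\,ds+i\int_t^1U_+(t-s)F(s)\,ds,
\]
so that $(i\partial_t+\Delta)\mathcal GF=F$. We claim that
\begin{equation}\label{G}
\|e^{\kappa\cdot x}\mathcal GF\|_X\le C_k\|e^{\kappa\cdot x}F\|_{X'},\qquad
F\in X',\quad\kappa\in\{0,k\}.
\end{equation}
By truncation we may assume that $F$ is bounded with compact support. Then
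$e^{\kappa\cdot x}\mathcal GF\in L^\infty_tL^2_x$, and by Proposition \ref{linear} it
suffices to estimate $\mathcal GF$ at $t=0$ and $t=1$. For $h\in C_0^\infty$,
\[
\langle\mathcal GF(1),h\rangle=-i\int_0^1\langle F(s),v(s)\rangle\,ds,\qquad
v(s)=U_-(1-s)^*h .
\]
Here $v$ is a free solution with
$\|e^{-\kappa\cdot x}v\|_{L^\infty_tL^2_x}\le C_k\|e^{-\kappa\cdot x}h\|_2$. By
Proposition \ref{linear} the same bound holds in $X$, and therefore
$\|e^{\kappa\cdot x}\mathcal GF(1)\|_2\le C_k\|e^{\kappa\cdot x}F\|_{X'}$. The time
$t=0$ is treated in the same way, which proves \eqref{G}.

Let $V^\sharp=\chi_{\{|x|>L\}}V$. Apply Duhamel's formula to $a_-(D)u$ from $t=0$
and to $a_+(D)u$ from $t=1$. This gives $u=u_*+\mathcal G(V^\sharp u)$, where
\[
u_*=U_-(t)u(0)+U_+(t-1)u(1)+\mathcal G\big(\chi_{\{|x|\le L\}}Vu\big).
\]
By \eqref{hardy}, \eqref{G} and Proposition \ref{linear}, both $u_*$ and
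$e^{k\cdot x}u_*$ lie in $X$. Choose $L$, depending on $k$, with
$C_k[V^\sharp]\le1/2$. The series $\sum_j(\mathcal GV^\sharp)^ju_*$ then converges to
$u$ in $X$, and it converges in the weighted norm as well. Thus
$e^{k\cdot x}u\in X$.

We may now apply Proposition \ref{linear} to $u$ itself. Its constant $C$ does not
depend on $k$, so we can fix a single $L$ with $C[V^\sharp]\le1/2$. After absorbing
the term with $V^\sharp$ we obtain
\[
\|e^{k\cdot x}u\|_X\le C\big(e^{\beta^2|k|^2/4}+e^{\alpha^2|k|^2/4}+e^{L|k|}\big).
\]
This is \eqref{apriori}, and Proposition \ref{core} applies.
\end{proof}

\section{Time-independent potentials}\label{sec7}

Here we smooth the solution with the heat semigroup of $H$, adapting the parabolic
regularization of \cite{EKPV1}, and use the exponential weight method of
Davies \cite{Da}.

\begin{proof}[Proof of Theorem \ref{thmB}]
Regard $h\in H^1$ as a function constant in time. Applying \eqref{sob} to smooth
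cutoffs of $h$ gives $\|h\|_Y\le C\|h\|_{H^1}$. So \eqref{VY} yields, for every
$\eps>0$,
\[
\int|V||h|^2dx\le\eps\|h\|_{H^1}^2+C_\eps\|h\|_2^2 .
\]
Thus $H$ has form domain $H^1$. Adding a constant to $V$ multiplies $u$ by a phase,
so we may assume that the form $\mathfrak q$ of $H$ satisfies
$\mathfrak q(h,h)\ge\frac12\|\nabla h\|_2^2$.

Let $\varphi=\max(-L,\min(k\cdot x,L))$ and $f=e^\varphi h$. Then
\begin{equation}\label{form}
\mathfrak q(h,e^{2\varphi}h)=\mathfrak q(f,f)-\|f\nabla\varphi\|_2^2
+2i\Im\int\bar f\,\nabla f\cdot\nabla\varphi\,dx .
\end{equation}
For $s>0$ and $h=e^{-r(s+it)H}h_0$, $r>0$, it follows that
\begin{align*}
\frac12\frac d{dr}\|f\|_2^2
&\le-\frac s2\|\nabla f\|_2^2+s|k|^2\|f\|_2^2+2|t||k|\|f\|_2\|\nabla f\|_2\\
&\le\Big(s+\frac{2t^2}s\Big)|k|^2\|f\|_2^2 .
\end{align*}
Integrating over $0<r<1$ and letting $L\to\infty$, we get
\begin{equation}\label{davies}
\big\|e^{k\cdot x}e^{-(s+it)H}h_0\big\|_2
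\le e^{(s+2t^2/s)|k|^2}\|e^{k\cdot x}h_0\|_2 .
\end{equation}

The function $u_s(t)=e^{-sH}u(t)$ also solves \eqref{sch}, and $\|Hu_s(t)\|_2\le C/s$.
By \eqref{davies} with $h_0=u_0$, we have
$\|e^{k\cdot x}u_s(t)\|_2\le Ce^{C_s|k|^2}$ for $0\le t\le1$. The real part of
\eqref{form}, as $L\to\infty$, gives
\[
\tfrac12\|\nabla(e^{k\cdot x}u_s)\|_2^2
\le\|Hu_s\|_2\|e^{2k\cdot x}u_s\|_2+|k|^2\|e^{k\cdot x}u_s\|_2^2 .
\]
In view of \eqref{sob}, $u_s$ satisfies \eqref{apriori} with constants depending on $s$.

Next use \eqref{davies} with $t=0$, once for $h_0=u(0)$ and once for $h_0=u(1)$.
Together with \eqref{gint} it shows that
\[
e^{|x|^2/(\beta^2+5s)}u_s(0)\in L^2,\qquad e^{|x|^2/(\alpha^2+5s)}u_s(1)\in L^2 .
\]
For small $s$ we have $(\alpha^2+5s)(\beta^2+5s)<16$, so $u_s\equiv0$ by Proposition
\ref{core}. Letting $s\to0$ gives $u_0=0$.
\end{proof}

\section{Further applications}\label{sec8}

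Consider the nonlinear equation
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=\mathcal N(u),\qquad
|\mathcal N(a)-\mathcal N(b)|\le C(|a|^\sigma+|b|^\sigma)|a-b|,\quad\mathcal N(0)=0,
\end{equation}
of which $\mathcal N(u)=\pm|u|^\sigma u$ is the model. We can now compare two
solutions at the level of finite mass or finite energy.

\begin{thm}
Let $u_1,u_2$ solve \eqref{nls} on $[0,T]$, and assume one of the following:
\begin{itemize}
\item[(i)] $\sigma=4/n$ and $u_1,u_2\in C([0,T];L^2)\cap L^{2(n+2)/n}_{t,x}$;
\item[(ii)] $n\ge3$, $0<\sigma\le4/(n-2)$ and $u_1,u_2\in C([0,T];H^1)$.
\end{itemize}
If $u_1-u_2$ satisfies \eqref{hardy}, then $u_1\equiv u_2$.
\end{thm}

\begin{proof}
The difference solves \eqref{sch} with $|V|\le W:=C(|u_1|^\sigma+|u_2|^\sigma)$. In
case (i), $W\in L^{(n+2)/2}_{t,x}$, and we use the triple with $\Pi=\R^n$ and
$q=p=2(n+2)/n$. In case (ii), $W\in C([0,T];L^s)$ with $s=\max(n/2,2/\sigma)$. We use
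the triple corresponding to this $s$ in \eqref{holder}, and $u_1-u_2\in X$ by
\eqref{sob}. In both cases $W\chi_{\{W>M\}}$ and $W\chi_{\{|x|>M\}}$ tend to zero in
the norm of \eqref{holder} as $M\to\infty$. In case (ii) this follows from the
compactness of $\{W(t)\}$ in $L^s$. So Theorem \ref{thmA} applies.
\end{proof}

\section{Concluding remarks}\label{sec9}

The constant in \eqref{hardy} is optimal, since free Gaussians give nonzero solutions
whenever $\alpha\beta>4T$. Theorem \ref{thmA} also fails for $\alpha\beta=4T$, by the
example with a complex potential $V=O((1+|x|^2)^{-1})$ in \cite{EKPV2}; for real
potentials at this endpoint see \cite{FS}. The exponent $n/2$ is optimal too. For
$n\ge3$ and every $s<n/2$, Koch and Tataru \cite{KoT} constructed a nonzero smooth
compactly supported solution of $\Delta u=Vu$ with $V\in L^s$. It is a stationary
solution of \eqref{sch} which satisfies \eqref{hardy} for all $\alpha$ and $\beta$.

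Two situations are not covered by our theorems. One is the sum of a nondecaying
time-independent potential and a decaying time-dependent one, which \cite{EKPV2}
treats when both are bounded and the second has Gaussian decay. Proposition
\ref{core} applies to such sums, but we have not verified \eqref{apriori} for them.
The other is a singularity such as $a/|x|^2$, where the singular part does not become
small upon truncation.

\begin{thebibliography}{99}

\bibitem{CF} B. Cassano and L. Fanelli, \emph{Sharp Hardy uncertainty principle and
Gaussian profiles of covariant Schr\"odinger evolutions}, Trans. Amer. Math. Soc.
\textbf{367} (2015), 2213--2233.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to
filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem{CW} R. R. Coifman and G. Weiss, \emph{Transference methods in analysis},
CBMS Regional Conf. Ser. in Math. 31, Amer. Math. Soc., 1977.

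\bibitem{Da} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge Univ.
Press, 1989.

\bibitem{EKPV1} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, \emph{Hardy's
uncertainty principle, convexity and Schr\"odinger evolutions}, J. Eur. Math. Soc.
\textbf{10} (2008), 883--907.

\bibitem{EKPV2} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, \emph{The sharp
Hardy uncertainty principle for Schr\"odinger evolutions}, Duke Math. J.
\textbf{155} (2010), 163--187.

\bibitem{FSW} L. Fanelli, Y. Song, Y. Wang, J. Zheng and R. Zhou, \emph{Magnetic
uncertainty in variable geometry}, arXiv:2604.20794.

\bibitem{FS} X.-M. Fu and T. Sun, \emph{Compactly supported real scalar potentials
realizing the Hardy uncertainty endpoint for Schr\"odinger evolutions},
arXiv:2609.20202.

\bibitem{Ha} G. H. Hardy, \emph{A theorem concerning Fourier transforms}, J. London
Math. Soc. \textbf{8} (1933), 227--231.

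\bibitem{IK} A. D. Ionescu and C. E. Kenig, \emph{$L^p$ Carleman inequalities and
uniqueness of solutions of nonlinear Schr\"odinger equations}, Acta Math.
\textbf{193} (2004), 193--239.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math.
\textbf{120} (1998), 955--980.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{On unique continuation for
nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{56} (2003),
1247--1262.

\bibitem{KS} C. E. Kenig and C. D. Sogge, \emph{A note on unique continuation for
Schr\"odinger's operator}, Proc. Amer. Math. Soc. \textbf{103} (1988), 543--546.

\bibitem{KoT} H. Koch and D. Tataru, \emph{Sharp counterexamples in unique
continuation for second order elliptic equations}, J. Reine Angew. Math.
\textbf{542} (2002), 133--146.

\bibitem{MSZ} C. Miao, Y. Song and R. Zhou, \emph{Geometric uncertainty principles
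for Schr\"odinger evolutions on negatively curved manifolds}, arXiv:2605.17233.

\bibitem{Se} I. Seo, \emph{From resolvent estimates to unique continuation for the
Schr\"odinger equation}, arXiv:1401.0901.

\bibitem{So} A. Soffer, \emph{Monotonic local decay estimates}, preprint, 2011.

\bibitem{W} T. H. Wolff, \emph{Unique continuation for $|\Delta u|\le V|\nabla u|$ and
related problems}, Rev. Mat. Iberoamericana \textbf{6} (1990), 155--200.

\end{thebibliography}

\end{document}
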